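# Random-Order Directed and Group Steiner Tree Are as Easy as Offline

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study online directed Steiner tree and online group Steiner tree with $k$ requests arriving in random order in an $n$-vertex graph. We obtain competitive ratio $O(\log nk)$ with unrestricted computation, and $O(\log (nk)\log k/\log\log k)$ in quasi-polynomial time. When $n$ and $k$ are polynomially related, the first bound is optimal and the second matches the offline hardness threshold. For group Steiner tree we also match the best known polynomial-time offline ratios, on trees and on general graphs. The proofs extend the learn-or-cover idea of Gupta, Kehne and Levin from independently sampled sets to random arborescences.

## 1. Introduction

We are given a digraph $G$ on $n$ vertices with arc costs $c_e\ge0$ and a root $r$. A *request* is a vertex set $g$. It is served once the purchased arcs contain a path from $r$ to some vertex of $g$.

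An adversary fixes a multiset of at most $k$ servable requests, which arrive in uniformly random order. Each must be served on arrival, and purchases are irrevocable. The algorithm knows $G$ and the bound $k\ge16$. Its competitive ratio compares its expected cost with the offline optimum OPT.

Singleton requests give *directed Steiner tree* (DST). Undirected graphs, with each edge replaced by two arcs, give *group Steiner tree* (GST). Vertex costs are handled by splitting vertices. We write $N\ge2$ for a known bound on request sizes; $N=n$ is always allowed.

### Previous results

**Offline.** Garg, Konjevod and Ravi [GKR] gave a polynomial-time $O(\log N\log k)$-approximation for GST on trees. With [FRT], this gives $O(\log n\log N\log k)$ on general graphs. Even on trees, the problem is $\log^{2-\varepsilon}k$-hard to approximate [HK].

In quasi-polynomial time, GST and DST have $O(\log^2k/\log\log k)$-approximations [CP, GLL, GN]. This is optimal, assuming the Projection Games Conjecture and that NP has no randomized subexponential-time algorithms [GLL]. The hardness holds for GST with $\log k=\Theta(\log n)$; see [CRSVZ, Corollary 27].

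**Adversarial order.** Alon et al. [AAABN] obtained $O(\log^2n\log k)$ for GST on trees and $O(\log^3n\log k)$ on general graphs. Chakrabarty et al. [CEKP] built on this to obtain a $\mathrm{polylog}(n)$ ratio for DST in quasi-polynomial time. Already for set cover, nearly two logarithmic factors are unavoidable, even with unrestricted computation [Lev].

**Random order.** Gupta, Kehne and Levin [GKL21] obtained a logarithmic ratio for set cover. Their method was extended to non-metric facility location [GKL24] and recast as regret minimization [GMR]. It has recently been applied to node-weighted Steiner tree and forest [KLLY]. To our knowledge, nothing better than the adversarial-order bounds was known for GST or DST.

### New results

**Theorem 1.** For every integer $1\le D\le\log_2k$, there is an $O(D\log nk)$-competitive random-order algorithm for arbitrary digraphs and requests. It runs in time $(nk)^{O(Dk^{1/D})}$.

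**Theorem 2.** Random-order GST has polynomial-time algorithms with ratio $O(\log N\log k)$ on trees and $O(\log n\log N\log k)$ on general undirected graphs.

The table takes $k=n^{\Theta(1)}$. Its first two rows use $D=1$ and $D=\lceil\log_2k/\log_2\log_2k\rceil$.

| Problem | Time | Previous online bound | New bound | Matches |
|---|---|---|---|---|
| DST, GST | unrestricted | polylog for DST, $O(\log^4n)$ for GST | $O(\log n)$ | unconditional lower bound (§7) |
| DST, GST | quasi-polynomial | as above | $O(\log^2n/\log\log n)$ | offline hardness |
| GST, trees | polynomial | $O(\log^3n)$ | $O(\log^2n)$ | best offline ratio |
| GST, graphs | polynomial | $O(\log^4n)$ | $O(\log^3n)$ | best offline ratio |

A polylogarithmic ratio for DST in polynomial time is open even offline, and we do not address it. In Theorem 1, real arithmetic, including exp and ln, is counted at unit cost.

### Approach

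The key idea of [GKL21] is that a random expensive request certifies progress of one of two kinds. Either a sample from the current distribution helps many future requests, or a multiplicative update moves that distribution toward the optimum.

Earlier applications sample sets or vertices independently from a fractional solution. That is not available here: arcs must be bought in connected patterns, and the flow relaxation of DST has gap $\Omega(\sqrt k)$ [ZK]. We instead learn a distribution over whole arborescences.

An arborescence may take about $k\log n$ bits to describe, so we charge each bit at the length scale where it matters (§3). A direct description still costs $\mathrm{OPT}\cdot\log n$ at each of $\log k$ scales. Our main structural lemma (§4) gives, in every digraph, a coarse-to-fine description with only logarithmic cost over all scales together. Section 5 combines these tools. Section 6 gives a separate polynomial-time learner for trees.

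## 2. From learning to covering

This section adapts the covering potential of [GKL21]. Measuring progress by halved distances follows [GKL24], and isolating the learner follows [GMR].

Let $K$ be the least power of two with $K\ge k$. Let $L$ be the least power of two with $L\ge16nK$.

Given a guess $\beta>0$, form an unweighted digraph $H$ as follows. Delete arcs of cost above $\beta$. Replace every other arc $e$ by a path of $\lfloor c_eL/(2\beta)\rfloor+1$ arcs. Keep only the part reachable from $r$, and restrict requests to it. Then:

- $H$ has $\mathrm{poly}(nk)$ vertices.
- An arborescence rooted at $r$ of cost at most $\beta$ becomes one with at most $L/2+n\le L$ arcs.
- Buying $s$ arcs of $H$ costs at most $2\beta s/L$ in $G$, if we buy an original arc when all its pieces have been bought.

Write $d$ for directed distance in $H$, and $d(A,B)$ for the least distance from a vertex of $A$ to a vertex of $B$. A subgraph is *rooted* if it contains $r$ and all its vertices are reachable from $r$ within it.

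**Definition.** An *$(\alpha,R)$-learner*, with $\alpha\ge1$, maintains a distribution over rooted subgraphs $X$ of $H$ with at most $6L$ arcs in expectation. It may draw a random seed at the start. It receives examples $(g_t,\kappa_t)$ with $L/K\le\kappa_t\le L$, and updates its distribution after each one. Let
$$\pi_t=\Pr_X[d(X,g_t)\le\kappa_t/2],$$
measured before update $t$.

We require that for each arborescence $T$ rooted at $r$ with at most $L$ arcs, there is a number $R_T$ such that
$$\sum_t\kappa_t\le\alpha\sum_t\kappa_t\pi_t+R_TL\tag{1}$$
for every example sequence whose sets $g_t$ all meet $T$. Here $R_T$ depends only on $T$ and the seed, and $\mathbb E R_T\le R$.

**Lemma 3.** An $(\alpha,R)$-learner for the graphs $H$ gives an $O(\alpha\log k+R)$-competitive random-order algorithm, with polynomial overhead.

*Proof.* Put $\Gamma=4\alpha\ln(1+K^2)+R$. The algorithm works in phases. A phase with guess $\beta$ starts with a fresh learner and the rooted subgraph $C=\{r\}$ of $H$. Define $\kappa(g)=d(C,g)$ if this is at least $L/K$, and $\kappa(g)=0$ otherwise. On request $g$:

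1. If $d_G(r,g)>\beta$, or the values $\kappa$ used in this phase sum to more than $4\Gamma L$, buy a shortest $r$–$g$ path in $G$. Start a new phase with guess $\max\{2\beta,d_G(r,g)\}$.
2. Otherwise let $\kappa=\kappa(g)\le L$, and add to $C$ a shortest path from $C$ to $g$. If $\kappa>0$, also add a sample $X$ with probability $\kappa/L$, and then give $(g,\kappa)$ to the learner.

Initially $\beta=0$. Requests at distance zero are then served for free, and any other request triggers step 1.

*Cost of a phase.* The values $\kappa$ sum to at most $(4\Gamma+1)L$. Samples cost at most six times this in expectation. Requests with $\kappa=0$ use at most $L$ arcs in total. We charge the path in step 1 to the new phase. So a phase costs $O(\Gamma\beta)$ in expectation, conditioned on the history at its start.

*Phases with $\beta\ge\mathrm{OPT}$.* We show that step 1 ends such a phase with probability at most $1/4$. Since always $d_G(r,g)\le\beta$, the history determines whether the next request is handled by step 2. Suppose it is.

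Let $U$ be the multiset of requests yet to arrive, and put
$$\rho=\sum_{g\in U}\kappa(g),\qquad \pi(g)=\Pr_X[d(X,g)\le\kappa(g)/2].$$
The quantity $\rho$ never increases, is at most $KL$, and is either zero or at least $L/K$.

The next request is uniform in $U$. So $X$ is bought with probability $\rho/(L|U|)$, independently of its value. If it is bought, every $g\in U$ with $d(X,g)\le\kappa(g)/2$ loses at least half of its contribution to $\rho$. The expected decrease of $\rho$ is therefore at least
$$\frac{\rho}{2L}\,\mathbb E_{g\sim U}[\kappa(g)\pi(g)].$$

The potential $\ln(1+K\rho/L)$ is concave in $\rho$, with derivative at least $1/(2\rho)$ when $\rho\ge L/K$. It thus decreases in expectation by at least $\mathbb E_{g\sim U}[\kappa(g)\pi(g)]/(4L)$. Summing over the phase gives
$$\mathbb E\sum_t\kappa_t\pi_t\le4L\ln(1+K^2).$$
Apply (1) with $T$ the image of an optimal solution. This gives $\mathbb E\sum_t\kappa_t\le\Gamma L$, and Markov's inequality gives the bound $1/4$.

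*Total cost.* Guesses below OPT sum to at most $2\,\mathrm{OPT}$. The first guess that reaches OPT is at most $2\,\mathrm{OPT}$. Each later guess doubles the previous one and is made with conditional probability at most $1/4$. So the expected sum of all guesses is $O(\mathrm{OPT})$. ∎

## 3. Learn or cover on a tree of choices

A *choice tree* is a finite rooted tree with the following data. Each internal node $u$ has a weight $\theta_u>0$. Its children are partitioned into nonempty sets $\mathrm{ch}(u,a)$, indexed by *options* $a$. An option is *branching* if it has at least two children.

A *plan* contains the root. At each internal node $u$ that it contains, it selects one option $a_u$ and contains $\mathrm{ch}(u,a_u)$. Positive distributions $p_u$ on the options define a random plan, by independent choices from the top down.

For a plan $\Pi$, define the weighted relative entropy
$$\Phi_\Pi=\sum_{u\in\Pi\text{ internal}}\theta_u\ln\frac1{p_u(a_u)}\ \ge0 .$$
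This is a "dilated entropy" in the sense of [HGPS].

A *target* is a pair $(Z,\kappa)$, where $\kappa>0$ and $Z$ is a set of nodes, none an ancestor of another. We require that for each $z\in Z$, the sum of $\kappa/\theta_u$ over the proper ancestors $u$ of $z$ is at most 1.

**Lemma 4.** Suppose each root–leaf path uses at most $D$ branching options. Given a target $(Z,\kappa)$, we can update the distributions in linear time so that every plan $\Pi$ meeting $Z$ satisfies
$$\kappa\le e(D+1)\,\kappa\Pr[\text{the old random plan meets }Z]+\Phi_\Pi^{\rm old}-\Phi_\Pi^{\rm new}.$$

*Proof.* Call a node *live* if it is a proper ancestor of a node of $Z$. Set $W(u)=\kappa$ for $u\in Z$, and $W(u)=0$ for all other non-live nodes. For live $u$, define from the bottom up
$$W(u,a)=\min\Big\{\kappa,\sum_{v\in \mathrm{ch}(u,a)}W(v)\Big\},\qquad W(u)=\theta_u\ln\sum_ap_u(a)e^{W(u,a)/\theta_u}.$$
All these values lie in $[0,\kappa]$. Call an option *saturated* if $W(u,a)=\kappa$. At each live node $u$ whose path from the root uses no saturated option, update
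$$p_u(a)\leftarrow p_u(a)\,e^{(W(u,a)-W(u))/\theta_u}.$$
The result is again a probability distribution.

*Learning.* Let $\Delta(u)$ be the total decrease of the terms of $\Phi_\Pi$ in the subtree of $u$. Consider $u\in\Pi$ whose path from the root uses no saturated option. We claim that
$$W(u)+\Delta(u)\ge\kappa\cdot\mathbf 1[\Pi\text{ meets }Z\text{ in the subtree of }u].$$
This is immediate if $u$ is not live. If $u$ is live, its own term decreases by $W(u,a_u)-W(u)$, so
$$W(u)+\Delta(u)=W(u,a_u)+\sum_{v\in\mathrm{ch}(u,a_u)}\Delta(v).$$
If $a_u$ is saturated, nothing below it changes, and the right side equals $\kappa$. Otherwise it equals $\sum_v(W(v)+\Delta(v))$, and induction applies. Hence $\Phi_\Pi$ decreases by at least $\kappa-W(\text{root})$.

*Covering.* Put $w=W/\kappa$ and $\eta_u=\kappa/\theta_u$. Let $P(u)$ be the probability that the old random plan, started at $u$, meets $Z$. Let $P(u,a)$ be this probability given option $a$.

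Suppose downward paths from $u$ use at most $j$ branching options. Suppose also that $\eta$ sums to at most $s\ge0$ along each path from $u$ to $Z$, excluding the last node. We claim that
$$P(u)\ge e^{-s}w(u)/(j+1).$$
The factor $j+1$ is the familiar depth loss in tree rounding [GKR, GLL].

The claim is immediate if $u$ is not live. For live $u$, put $s'=s-\eta_u\ge0$. We first show that every option satisfies
$$P(u,a)\ge e^{-s'}w(u,a)/(j+1).\tag{2}$$
For an option with one child, this is the induction hypothesis. For a branching option, put $c=e^{-s'}/j$. Independence and induction give
$$P(u,a)\ge1-e^{-c\sum_vw(v)}\ge(1-e^{-c})\,w(u,a)\ge\frac c{1+c}\,w(u,a),$$
which implies (2).

Next, $e^{\eta y}\le1+(e^\eta-1)y$ for $y\in[0,1]$, and $\ln(1+y)\le y$. So
$$w(u)\le\frac{e^{\eta_u}-1}{\eta_u}\sum_ap_u(a)w(u,a)\le e^{\eta_u}\sum_ap_u(a)w(u,a).$$
Averaging (2) over $a$ proves the claim. At the root it gives $W(\text{root})\le e(D+1)\kappa P(\text{root})$. Together with the learning bound, this proves the lemma. ∎

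## 4. Describing a directed tree at all scales

Let $F$ be a digraph on $\nu\ge2$ vertices, with directed distance $\delta$. A *labelled tree* is a rooted tree whose nodes carry labels in $V(F)$, such that the distance from each parent's label to its child's label is at most 1. Fix a uniformly random ordering of $V(F)$.

**Lemma 5.** Let $M$ be a power of two. To each labelled tree $\tau$ with at most $M$ nodes we can assign, in polynomial time, bit strings $\sigma_b(\tau)$ for $b=M,M/2,\dots,1$, with these properties.

**(a)** Given the strings $\sigma_{b'}$ for all $b'>b$, the possible values of $\sigma_b$ form a prefix-free set.

**(b)** For every fixed $\tau$, we have $\mathbb E\sum_bb\,|\sigma_b(\tau)|=O(M\log(\nu M))$.

**(c)** Suppose $\tau$ and $\tau'$ have the same root label and the same strings $\sigma_{b'}$ for all $b'\ge b$. Then for every label $v'$ of $\tau'$, some label $v$ of $\tau$ has $\delta(v,v')\le4b$.

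The proof uses a random ordering and telescoping volume ratios, as in [FRT]. In place of balls it uses the set of vertices lying between two points of a walk. Related sets appear in Fineman's reachability algorithm [Fin].

*Proof.* We first treat a walk $P(0),\dots,P(\lambda)$, where $\lambda$ is a power of two and $\delta(P(t),P(t+1))\le1$. Extend it by $P(t)=P(0)$ for $t<0$ and $P(t)=P(\lambda)$ for $t>\lambda$.

For an interval $I=[s,t]$ with integer endpoints, let
$$Q(I)=\{v:\ \delta(P(s),v)\le t-s\ \text{ and }\ \delta(v,P(t))\le t-s\}.$$
This set contains $P(s)$. By the triangle inequality, $I\subseteq J$ implies $Q(I)\subseteq Q(J)$.

*Hubs.* For a power of two $b\le\lambda$ and $0\le i<\lambda/b$, let the hub $h_{b,i}$ be the first vertex of $Q([ib,(i+1)b])$ in the random ordering. For $b\le2\lambda$, also put $h_{b,i}=P(0)$ if $i<0$, and $h_{b,i}=P(\lambda)$ if $ib\ge\lambda$. In every case $h_{b,i}\in Q([ib,(i+1)b])$.

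*Encoding a hub from coarser hubs.* Fix $b\le\lambda$ and $0\le i<\lambda/b$. Put $j=\lfloor i/2\rfloor$ and
$$I=[ib,(i+1)b],\qquad I^+=[2b(j-1),\,2b(j+2)],$$
$$S=\{v:\ \delta(h_{2b,j-1},v)\le4b\ \text{ and }\ \delta(v,h_{2b,j+1})\le4b\}.$$
The set $S$ is determined by the endpoints of the walk and the hubs at scale $2b$. We claim that
$$Q(I)\subseteq S\subseteq Q(I^+).\tag{3}$$

For $v\in Q(I)$, the route $h_{2b,j-1}\to P(2bj)\to P(ib)\to v$ has length at most $2b+b+b$. The route $v\to P((i+1)b)\to P(2b(j+1))\to h_{2b,j+1}$ has length at most $b+b+2b$. This gives the first inclusion.

For $v\in S$, the routes $P(2b(j-1))\to h_{2b,j-1}\to v$ and $v\to h_{2b,j+1}\to P(2b(j+2))$ each have length at most $6b$, the length of $I^+$. This gives the second.

Encode $h_{b,i}$ by its position $x$ within $S$ in the random ordering. Use Elias's prefix-free code, which has length at most $1+2\log_2x$. By (3), $x$ is at most the position within $Q(I^+)$ of the first vertex of $Q(I)$. These two sets do not depend on the ordering, so
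$$\mathbb Ex\le\frac{|Q(I^+)|+1}{|Q(I)|+1}\le\frac{|Q(I^+)|}{|Q(I)|}.$$
Write $f(I)=\log_2|Q(I)|$. By Jensen's inequality, the expected code length is at most $1+2(f(I^+)-f(I))$.

*Telescoping.* For real $t$ and $\rho>0$, let $f_t(\rho)$ be the maximum of $f(J)$ over intervals $J\subseteq[t-\rho,t+\rho]$ with integer endpoints, or 0 if there are none. It is nondecreasing in $\rho$ and lies in $[0,\log_2\nu]$.

For $t$ in the middle half of $I$, we have $[t-b/4,t+b/4]\subseteq I$ and $I^+\subseteq[t-4b,t+4b]$. Hence
$$b\,\big(f(I^+)-f(I)\big)\le2\int_I\big(f_t(4b)-f_t(b/4)\big)\,dt .$$
For fixed $t$, the integrand sums over all scales $b$ to at most $4\log_2\nu$. So if each code at scale $b$ is weighted by $b$, the expected total weighted length is at most
$$\lambda(1+\log_2\lambda)+16\lambda\log_2\nu.\tag{4}$$

*Approximation.* Suppose walks $P$ and $P'$ have the same length, endpoints and hubs at scale $b$. For an integer $0\le t\le\lambda$, take $i=\lfloor t/b\rfloor-1$. The route $P(ib)\to h_{b,i}\to P'((i+1)b)\to P'(t)$ shows that
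$$\delta(P(ib),P'(t))\le3b.\tag{5}$$

*Trees.* Partition the nodes of $\tau$ into *long paths* by joining each internal node to one child of greatest height. A node of height at least $b$ then lies on a long path with at least $b$ edges.

Each long path with at least one edge gives a walk of labels. Pad its length $\lambda$ to the next power of two by repeating the last label. Each $\lambda$ is at most $M$, and their sum is at most $2M$.

The string $\sigma_b$ consists of:

1. for each walk with $\lambda=b$, a bit 1 followed by fixed-length names of its two endpoints;
2. a bit 0;
3. the codes of the scale-$b$ hubs of all walks with $\lambda\ge b$, in the order in which the walks were introduced.

Given the earlier strings, this string is self-delimiting and determines all hubs at scale $b$. This proves (a). The endpoints of a walk contribute $O(\lambda\log\nu)$ to the weighted length, so summing (4) over the walks proves (b).

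For (c), consider a node of $\tau'$. If its depth is below $b$, use the common root label. Otherwise its ancestor $b$ steps up has height at least $b$, and so lies on a walk with $\lambda\ge b$. Apply (5) to this walk and its counterpart in $\tau$, then go $b$ steps down. ∎

## 5. Proof of Theorem 1

We construct an $(e(D+1),\,O(D\log nk))$-learner. Lemma 3 then gives the theorem. The recursion on tasks follows the offline algorithms of [CP, GLL, GN]. The new step is to reveal each recursive choice gradually, using Lemma 5.

Let $m=\log_2(16K)$, and let $b_i=L/2^i$ for *levels* $i=0,\dots,m$. The $D+1$ distinct levels $\lfloor tm/D\rfloor$, for $t=0,\dots,D$, are called *exact*. For an exact level $j<m$, write $j'$ for the next exact level.

Put $M=4\cdot2^{\lceil m/D\rceil}$. Then
$$M=O(k^{1/D}),\qquad D\log M=O(\log k),\qquad 4b_j\le Mb_{j'}\le8b_j .$$

### Tasks and splits

A *task* at exact level $j$ is a triple $(u,Y,s)$, with integer $s\le b_j$, such that $H$ has an arborescence rooted at $u$ that contains the vertex set $Y$ and has at most $s$ arcs. Call such an arborescence a *witness*.

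A *split* of this task consists of:

- a rooted tree on $\{1,\dots,q\}$ with root 1 and $q\le M$;
- labels $u_1=u,u_2,\dots,u_q\in V(H)$;
- budgets $s_1,\dots,s_q$ with sum at most $s$;
- a map $\psi:Y\to\{1,\dots,q\}$.

We require each $(u_x,Y_x,s_x)$ to be a task at level $j'$, where
$$Y_x=\psi^{-1}(x)\cup\{u_y:y\text{ is a child of }x\}.$$

Every witness yields a split. We use the standard fact that an arborescence with $a\ge2$ arcs is the union of two arc-disjoint arborescences with at least $a/3$ arcs each. Apply it repeatedly to pieces with more than $b_{j'}$ arcs. This leaves at most $3b_j/b_{j'}\le M$ pieces.

Use the roots and sizes of the pieces as labels and budgets. Number one piece rooted at $u$ as 1, and make the other pieces rooted at $u$ its children. The parent of any remaining piece is the piece containing the arc that enters its root. Map each vertex of $Y$ to a piece containing it. Each piece is then a witness for its own task.

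### The choice tree

Let $F_{j'}$ be the digraph with an arc $(v,w)$ whenever $d(v,w)\le b_{j'}$. The tree of a split is a labelled tree in $F_{j'}$, so Lemma 5 assigns strings $\sigma_b$ to the split. The random ordering of $V(H)$ is the learner's seed.

For $j<i<j'$, two splits of a task are in the same *$i$-class* if their strings agree for all $b\ge b_i/b_{j'}$. All splits of the task form one $j$-class, which we identify with the task itself.

The root of the choice tree is the task $(r,\emptyset,L)$ at level 0. Tasks at level $m$ are leaves. Below a task at exact level $j<m$, the tree is built as follows.

- An $i$-class with $j\le i<j'-1$ has one option for each $(i+1)$-class inside it, with that class as the only child. The option's initial probability is proportional to $2^{-\ell}$, where $\ell$ is the total length of the newly fixed strings. By Lemma 5(a) and Kraft's inequality, this probability is at least $2^{-\ell}$.
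- A $(j'-1)$-class has one option for each split inside it. The children of this option are the split's $q$ tasks. The initial distribution is uniform.

Nodes at level $i$ have weight $20b_i$. Each root–leaf path uses at most $D$ branching options.

Every set $Y$ that occurs has size at most $DM$. So a task has at most
$$M\cdot\big(M\,|V(H)|\,(L+1)\big)^M\cdot M^{DM}=(nk)^{O(M)}\tag{6}$$
candidate splits. The Dreyfus–Wagner dynamic program [DW], which also applies to digraphs, finds a witness or rules one out in time $3^{|Y|}\mathrm{poly}(nk)$. The whole choice tree can therefore be built in time $(nk)^{O(DM)}$.

Given a plan, let $X$ be the union of fixed witnesses for its leaves. By induction from the leaves, the part of $X$ below a task $(u,Y,s)$ has at most $s$ arcs, contains $u$ and $Y$, and is reachable from $u$. So $X$ is rooted, has at most $L$ arcs, and contains every label of every selected split. The learner's distribution is that of $X$ for a random plan.

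### The update

Given an example $(g,\kappa)$, choose $i$ with $10b_i\le\kappa<20b_i$. Since $L/K\le\kappa\le L$, we have $1\le i\le m$. Define a set $Z$ of level-$i$ nodes:

- If $i$ is exact, $Z$ contains the tasks $(u,Y,s)$ with $d(u,g)\le\kappa/2$.
- Otherwise, $Z$ contains the classes in which *every* split has a label $v$ with $d(v,g)\le\kappa/2$.

The pair $(Z,\kappa)$ is a target, because $\sum_{l<i}\kappa/(20b_l)<\sum_{l<i}2^{l-i}<1$. Update by Lemma 4. Every plan that meets $Z$ has $d(X,g)\le\kappa/2$, so the probability in Lemma 4 is at most $\pi_t$.

### Analysis

Fix an arborescence $T$ rooted at $r$ with at most $L$ arcs. Cut it into pieces recursively as above. The resulting splits do not depend on the seed, and they define a plan $\Pi$. At exact level $j$, each piece is $T$ itself or has more than $b_j/3$ arcs. So $\Pi$ has at most $3L/b_j$ tasks at that level.

*The plan $\Pi$ meets $Z$ whenever $g$ meets $T$.* Let $v\in g\cap V(T)$. If $i$ is exact, take a level-$i$ piece containing $v$. The distance from its root to $v$ is at most $b_i\le\kappa/2$, so its task is in $Z$.

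Otherwise $j<i<j'$ for some exact $j$. Take a level-$j'$ piece containing $v$, and let $u'$ be its root. Then $u'$ is a label of a split selected by $\Pi$, and $\Pi$ contains the $i$-class of that split. Apply Lemma 5(c) with $b=b_i/b_{j'}$. Every split in this class has a label $w$ with $d(w,u')\le4b_i$. Thus
$$d(w,g)\le4b_i+b_{j'}\le5b_i\le\kappa/2,$$
and the class is in $Z$.

Summing Lemma 4 over the examples now gives (1), with $\alpha=e(D+1)$ and $R_TL$ equal to the initial value of $\Phi_\Pi$.

*The initial potential.* Consider a task of $\Pi$ at exact level $j<m$, together with its classes in $\Pi$. A string $\sigma_b$ that is fixed by an option at level $i$ has $b\ge b_{i+1}/b_{j'}$. The weight of that node is therefore at most $40\,b\,b_{j'}$. The final uniform choice has weight $40b_{j'}$.

By Lemma 5(b) and (6), these nodes contribute in expectation at most
$$40b_{j'}\Big(\mathbb E\sum_bb\,|\sigma_b|+O(M\log nk)\Big)=O(b_{j'}M\log nk)=O(b_j\log nk).$$
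There are at most $3L/b_j$ such tasks at each of $D$ levels. Hence $\mathbb ER_T=O(D\log nk)$, which proves Theorem 1. ∎

## 6. Proof of Theorem 2

Let $G$ be a tree, oriented away from $r$, so that $H$ is also a tree. We give a deterministic polynomial-time $(O(\log N),\,O(\log N\log k))$-learner. It uses promotions and demotions in the style of Winnow [Lit]. It keeps one vector per scale, and all scales share one budget.

Let $\mathcal B$ be the set of powers of two in $[L/(8K),L]$, so $|\mathcal B|=O(\log k)$. For $b\in\mathcal B$, let $V_b$ be the set of vertices whose depth is a positive multiple of $b$. The *$b$-stem* of $v\in V_b$ consists of the $b$ arcs directly above $v$.

Maintain numbers $x_{b,v}\ge0$ for $b\in\mathcal B$ and $v\in V_b$, initially zero. Define
$$y_b(e)=\sum_{v:\ e\text{ in the }b\text{-stem of }v}x_{b,v},\qquad y(e)=\max_by_b(e),\qquad \mathrm{cost}(x)=\sum_ey(e).$$

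**Sampling.** Let $z(v)$ be the minimum of 1 and the values $y(e)$ on the path from $r$ to $v$. As in [GKR], keep each arc $(u,v)$ independently with probability $z(v)/z(u)$, where $0/0=0$. Let $X$ be the component of $r$. Then $\Pr[v\in X]=z(v)$, so $X$ has at most $\mathrm{cost}(x)$ arcs in expectation.

**Update.** Given $(g,\kappa)$, choose $b\in\mathcal B$ with $4b\le\kappa<8b$. If some vertex of $g$ has depth below $2b$, then $\pi_t=1$ and we do nothing.

Otherwise, for each $v\in g$, let $\hat v$ be its deepest ancestor in $V_b$ with $d(\hat v,v)\ge b$. Then $d(\hat v,v)<2b\le\kappa/2$. Let $\hat g=\{\hat v:v\in g\}$.

A *cut* is a subset of $V_b$ that meets every path from $r$ to $\hat g$. Find an inclusion-minimal cut $A$ of minimum weight $\sum_{v\in A}x_{b,v}$. Minimality gives $|A|\le N$. If the weight is at least $1/4$, do nothing. Otherwise:

- **Promote.** Set $x_{b,v}\leftarrow2x_{b,v}+1/(4N)$ for all $v\in A$.
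- **Demote**, repeating while $\mathrm{cost}(x)>6L$. Assign each arc $e$ to a scale $a\in\mathcal B$ that maximizes $y_a(e)$. Let $\gamma_{a,v}\in[0,a]$ count the arcs of the $a$-stem of $v$ that are assigned to $a$. Multiply every $x_{a,v}$ by $1-\gamma_{a,v}/(2a)$.

Call $\sum_{b,v}b\,x_{b,v}$ the *mass*. A promotion at scale $b$ raises it by at most $b/2\le L/2$. A demotion lowers it by $\frac12\sum\gamma_{a,v}x_{a,v}=\mathrm{cost}(x)/2>3L$. So there are no more demotions than promotions. The learner runs in polynomial time and has $\mathrm{cost}(x)\le6L$ whenever it is sampled.

**Lemma 6 (covering).** If the minimum cut has weight at least $1/4$, then $\pi_t\ge1/\alpha$, where $\alpha=8(1+\ln 2N)$.

*Proof.* This is a second-moment form of the argument in [GKR]. By max-flow min-cut, there are values $f_w\ge0$ for $w\in\hat g$, with sum $1/4$, such that the subtree of each $v\in V_b$ has total value at most $x_{b,v}$. Discard the values below $1/(8N)$. The remaining total $\phi$ lies in $[1/8,1/4]$.

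Let $\bar f(v)$ be the remaining value in the subtree of $v$. Each path from $r$ to $\hat g$ is a union of $b$-stems, so the flow on any arc $e$ is at most $y_b(e)$. Hence $\bar f(v)\le z(v)$ for all $v$.

Let $\xi=\sum_wf_w\mathbf 1[w\in X]/z(w)$, summed over the remaining $w$. Then $\mathbb E\xi=\phi$. Writing $w\wedge w'$ for the lowest common ancestor,
$$\mathbb E\xi^2=\sum_{w,w'}\frac{f_wf_{w'}}{z(w\wedge w')}\le\sum_wf_w\sum_{w'}\frac{f_{w'}}{\bar f(w\wedge w')}.$$
Let $w=w_0,w_1,\dots$ be the path from $w$ up to $r$. The inner sum equals
$$1+\sum_{i\ge1}\frac{\bar f(w_i)-\bar f(w_{i-1})}{\bar f(w_i)}\le1+\ln\frac{\phi}{f_w}\le1+\ln2N.$$
So $\Pr[\xi>0]\ge\phi^2/\mathbb E\xi^2\ge1/\alpha$. If $\xi>0$, then $X$ meets $\hat g$, and $d(X,g)\le\kappa/2$. ∎

**Lemma 7 (learning).** Suppose all examples meet an arborescence $T$ rooted at $r$ with at most $L$ arcs. Then the values $\kappa$ of the examples that cause promotions sum to at most $48|\mathcal B|L\ln4N$.

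*Proof.* Let $T_b$ consist of the vertices of $V_b\cap V(T)$ whose height in $T$ is at least $b$. Below each one, choose a downward path of $b$ arcs in $T$. These paths are arc-disjoint, so $|T_b|\le L/b$.

Let $x^*_{b,v}=\mathbf 1[v\in T_b]$, and let $y_b^*$ be the corresponding loads. We first show that
$$\mathrm{cost}(x^*)\le3L.\tag{7}$$
The loads vanish outside $T$, so
$$\mathrm{cost}(x^*)\le L+\sum_b\sum_e(y_b^*(e)-1)_+ .$$

The set $T_b\cup\{r\}$ forms a tree under ancestry. Suppose one of its vertices has $c\ge1$ children. At each of the $b$ depths below that vertex, the loads $y_b^*$ sum to $c$, so their excess over 1 sums to at most $c-1$. Hence $\sum_e(y_b^*(e)-1)_+$ is at most $b$ times the number of leaves in $T_b$.

These leaves are pairwise incomparable and have height at least $b$. They therefore lie on distinct long paths of $T$ (as defined in §4), each with at least $b$ arcs. A long path with $\lambda$ arcs is charged at most $\sum_{b\le\lambda}b\le2\lambda$ over all scales. This proves (7).

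Now consider the potential
$$\Phi=\sum_bb\Big(\sum_{v\in V_b}x_{b,v}-\sum_{v\in T_b}\ln(1+4Nx_{b,v})\Big).$$
Initially $\Phi=0$. Since $x-\ln(1+4Nx)\ge-\ln4N$ for $x\ge0$, we always have $\Phi\ge-|\mathcal B|L\ln4N$.

In a promotion, take $v\in g\cap V(T)$. The cut $A$ contains a vertex $u$ on the path from $r$ to $\hat v$, and $u\in T_b$. The quantity $1+4Nx_{b,u}$ doubles. So $\Phi$ falls by at least $b(\ln2-\frac12)\ge b/6\ge\kappa/48$.

In a demotion, the mass falls by more than $3L$. Since $-\ln(1-t)\le2t$ on $[0,\frac12]$, the logarithmic terms raise $\Phi$ by at most
$$\sum_{a,v}\gamma_{a,v}x^*_{a,v}\le\mathrm{cost}(x^*)\le3L.$$
So demotions do not increase $\Phi$, and the lemma follows. ∎

Lemmas 6 and 7 give (1) with $\alpha=O(\log N)$ and $R=O(\log N\log k)$. Lemma 3 then proves Theorem 2 for trees.

For a general undirected graph we use [FRT]: one can efficiently sample a tree on the same vertices whose distances dominate those of $G$ and exceed them by a factor $O(\log n)$ in expectation. Sample this tree before any request arrives, and run the tree algorithm on it. For each tree edge purchased, buy a shortest path in $G$ between its endpoints. The expected optimum in the tree is $O(\log n)\,\mathrm{OPT}$, which completes the proof. ∎

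## 7. Lower bound and a consequence

**The ratio $O(\log nk)$ is optimal for $k=\Theta(n)$, even for DST.** We adapt the set cover lower bound of [GKL21] to a graph known in advance.

Take a complete binary tree of depth $q$, with free arcs from children to parents. Add a root $r$ with a unit-cost arc to every leaf. Choose a uniformly random leaf. For $i=1,\dots,q$, request its ancestor at depth $i$ exactly $2^{q-i}$ times. Then $\mathrm{OPT}=1$ and $n,k=\Theta(2^q)$.

By postponing purchases, we may assume that the algorithm buys one leaf when a request is unserved, and none otherwise. It then owns exactly one leaf below the deepest vertex requested so far.

With probability more than $1/2$, depth $i$ is requested before any greater depth. Given this, the new request is unserved with probability at least $1/2$, because it is uniform among the depth-$i$ vertices consistent with the earlier requests. So every algorithm pays at least $q/4=\Omega(\log nk)$ in expectation.

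**Corollary 8.** Suppose requests are drawn independently from unknown distributions $\mathcal D_1,\dots,\mathcal D_k$ and arrive in a fixed order. Given one sample from each distribution, the ratios of Theorems 1 and 2 are achievable against $\mathbb E[\mathrm{OPT}]$, up to a factor 2.

*Proof.* We use the reduction of [GKL24]. Run the random-order algorithm on the shuffled samples $\hat g_t$ and buy its output. Then serve each real request $g_t$ by a cheapest augmentation.

Let $C_t$ be the solution just before $\hat g_t$ was processed. Serving $g_t$ costs at most as much as augmenting $C_t$ to serve it. Since $C_t$ is independent of both $g_t$ and $\hat g_t$, this has the same expectation as the cost of augmenting $C_t$ to serve $\hat g_t$. That cost is at most what the simulation paid in that round. Summing over $t$ proves the claim. ∎
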